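\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Aone}{\mathbb{A}^1}
\newcommand{\grE}{\mathsf{E}}
\newcommand{\grZ}{\mathsf{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\SK}{\mathrm{SK}_1}
\newcommand{\inv}{^{-1}}
\newcommand{\sh}{^{\sharp}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PSO}{PSO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\El}{El}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
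\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[proposition]{Example}

\begin{document}
\title{$R$-equivalence for a graded reductive group and its generic fiber}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\grZ$ be a graded field of any characteristic, with quotient field $q(\grZ)$, and let $G$ be a graded reductive group over $\grZ$. We show that $G(\grZ)/R\cong G(q(\grZ))/R$, and we compute this group over the field $\grZ_0$. The known comparison theorems for $\SK$ and unitary $\SK$ are special cases. As applications we obtain groups of type $E_8$ that are not stably rational, and a negative answer to the Kneser--Tits problem in type $E_8$.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a reductive group scheme (with connected fibers) over a commutative ring $B$. Write $B\langle X\rangle$ for the localization of $B[X]$ at the polynomials whose values at $0$ and $1$ are units. Following \cite{GS}, set
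$$
G(B)/R\,=\,G(B)/RG(B),\qquad\text{where}\quad RG(B)=\{g(1)\mid g\in G(B\langle X\rangle),\ g(0)=1\}.
$$
Over a field this is Manin's group of $R$-equivalence classes.

Let $\grZ$ be a graded field, that is, a commutative ring graded by a torsion-free abelian group $\Gamma_\grZ$, in which $1\neq0$ and every nonzero homogeneous element is a unit. We take $\Gamma_\grZ$ to be the set of degrees that occur, and write $q(\grZ)$ for the quotient field. A \emph{graded reductive group} over $\grZ$ is a reductive group scheme $G=\Spec A$ over $\grZ$ such that $A$ is a graded $\grZ$-algebra, with degrees in a torsion-free abelian group containing $\Gamma_\grZ$, and the Hopf algebra maps preserve degrees. Our main result is:

\begin{theorem}\label{th:main}
For every graded reductive group $G$ over a graded field $\grZ$, the canonical map
$$
G(\grZ)/R\ \longrightarrow\ G(q(\grZ))/R
$$
is an isomorphism.
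\end{theorem}

Wadsworth and Yanchevski\u\i\ \cite{WY} proved that $\SK(\grE,\tau)\cong\SK(q(\grE),\tau)$ for a graded division algebra $\grE$ with a unitary graded involution $\tau$. The nonunitary version is due to Hazrat and Wadsworth \cite[Th.~5.7]{HW}. These are the instances of Th.~\ref{th:main} for two particular groups of type $A$ (Cor.~\ref{cor:SK}). Th.~\ref{th:main} puts no condition on the type, the isotropy, or the characteristic. Its one hypothesis, that $G$ be graded, cannot be omitted (Example~\ref{ex:sharp}).

The proof also gives a formula. Suppose $\grZ=k[t_1^{\pm1},\dots,t_n^{\pm1}]$ with its standard grading and $n\ge1$; the general case is a direct limit of such cases. The fiber $H$ of $G$ at $t_1=\dots=t_n=1$ is a reductive $k$-group, and the grading gives an action on $H$ of a finite diagonalizable group $\mu$. Let $\Lambda(H,\mu)$ be the group of fixed points $H^\mu(k)$ modulo the relation generated by $\mu$-equivariant rational curves. (The precise definitions are in \S\,2.)

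\begin{theorem}\label{th:formula}
In this setting, let $S$ be a maximal $k$-split torus of $H^\mu$, and let $C$ be its centralizer in $H$. Then
$$
G(q(\grZ))/R\ \cong\ \Lambda(C/S,\mu).
$$
\end{theorem}

When $k$ is algebraically closed the right side is an explicit finite group (Cor.~\ref{cor:closed}). The formula can be evaluated for exceptional groups, and in \S\,5 we deduce the following. As usual, $G(K)^+$ is the subgroup generated by the $K$-points of the unipotent radicals of the parabolic $K$-subgroups.

\begin{theorem}\label{th:E8}
\begin{enumerate}
\item[(a)] Over $K=\C(t_1,\dots,t_9)$ there is a simple group $G$ of type $E_8$ with $G(K)/R\cong\Z/2\Z$.
\item[(b)] Over $K=\Q(x,t_1,t_2,t_3)$ there is an isotropic simple group $G$ of type $E_8$, with Tits index $E_{8,1}^{91}$, such that $G(K)\neq G(K)^+$.
\end{enumerate}
Neither group is stably rational over $K$.
\end{theorem}

The Kneser--Tits problem asks whether $G(K)=G(K)^+$ for a simply connected, absolutely almost simple, isotropic group $G$; see \cite{G3}. The earlier counterexamples known to us are all of classical type, and we know of no earlier nonrational group of type $E_8$. The answer is positive for the indices $E_{8,2}^{66}$ \cite{PTW} and $E_{8,2}^{78}$ \cite{ACP}, \cite{T}, and for all groups over fields of separable dimension at most $2$ \cite{Ce}.

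Apart from \cite{WY} and \cite{HW}, the work closest to Th.~\ref{th:main} is that of Stavrova \cite{S1}, which builds on \cite{ChGP}. It concerns Laurent polynomial rings $\grZ$ in characteristic $0$, where our graded groups are the loop reductive groups of \cite{GP}. With $\widehat K=k((t_1))\cdots((t_n))$, she proved that $G(q(\grZ))/R\cong G(\widehat K)/R$. For $G$ semisimple with all simple factors of split rank at least $2$, she also proved that the Whitehead groups over $\grZ$ and $\widehat K$ agree. Thus the comparison between $\grZ$ and $q(\grZ)$ was available for Whitehead groups in rank at least $2$ and characteristic $0$. By her first result, Th.~\ref{th:formula} also computes $G(\widehat K)/R$ in characteristic $0$. We do not otherwise treat Henselian fields; for groups with good reduction over such fields see \cite{GS} and \cite[Th.~2.4]{Ce}.

The arguments of \cite{WY} and \cite{HW} use divisors of twisted polynomial rings and induction on $n$. We use instead the substitution $t_i\mapsto t_iw^{n_i}$, which joins a bounded point to its residue by a rational curve. This is a form of the familiar homotopy trick for graded rings, and it is related to the ``diagonal argument'' of \cite{S1}. Our Lemma~\ref{lem:bounded} is an analogue of the Bruhat--Tits--Rousseau boundedness theorem and of the anisotropy criterion for loop groups in \cite{GP}. Lemma~\ref{lem:spec} is an equivariant version of the specialization of $R$-equivalence in \cite{Ko} and \cite{G2}.

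\section{Graded reductive groups and equivariant curves}

We use \cite{SGA} and \cite{CGP} for reductive groups. Let $G=\Spec A$ be a graded reductive group over $\grZ$.

The Hopf algebra $A$ is given by finitely many homogeneous generators, relations and formulas. Their coefficients lie in $\grZ_\Delta=\bigoplus_{\delta\in\Delta}\grZ_\delta$ for some finitely generated subgroup $\Delta\subseteq\Gamma_\grZ$. Since $\grZ$ is free over $\grZ_\Delta$, the group $G$ descends to a graded reductive group over $\grZ_\Delta$. Both sides of Th.~\ref{th:main} commute with the direct limit over such $\Delta$, and there is nothing to prove if $\Gamma_\grZ=0$. So, until Th.~\ref{th:main} is proved, \emph{we assume that $\Gamma_\grZ$ is finitely generated and nonzero}. Put $k=\grZ_0$ and $K=q(\grZ)$, and identify $\grZ$ with the group algebra $k[\Gamma_\grZ]$, with basis $\{t^\gamma\}$.

The inclusion of $\Gamma_\grZ$ in the divisible group $\Gamma_\grZ\otimes\Q$ extends to the grade group of $A$. After regrading along this map, $A$ is graded by a lattice $\Gamma$ containing $\Gamma_\grZ$ with finite index. Set
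$$
\grZ'=k[\Gamma],\qquad M=\Gamma/\Gamma_\grZ,\qquad \mu=\Spec k[M].
$$
An action of $\mu$ on an affine $k$-scheme is the same as an $M$-grading of its coordinate ring. We allow the characteristic to divide $|M|$. For any $\grZ$-algebra $B$, the ring $B'=B\otimes_\grZ\grZ'$ is $M$-graded with $B'_0=B$. In particular $K'=q(\grZ')$ is an $M$-graded field.

Let $H$ be the fiber of $G$ at the point where every $t^\gamma$ equals $1$. Grade $k[H]$ by $M$, giving the image of $A_\gamma$ the degree $-\gamma+\Gamma_\grZ$. Then $\mu$ acts on $H$ by group automorphisms. The map $a\mapsto\overline a\otimes t^\gamma$, for $a\in A_\gamma$, identifies $A$ with $\bigoplus_{\gamma\in\Gamma}k[H]_{-\gamma}t^\gamma$ and $A\otimes_\grZ\grZ'$ with $k[H]\otimes_k\grZ'$. Hence
\begin{equation}\label{eq:points}
G(B)\,=\,H(B')^\mu,
\end{equation}
where the right side is the group of degree-preserving $k$-algebra maps $k[H]\to B'$. In particular $H^\mu(k)\subseteq G(\grZ)$.

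Conversely, the same formulas attach to any smooth affine $k$-group $Y$ with $\mu$-action a graded $\grZ$-group $Y\sh$. It becomes isomorphic to $Y_{\grZ'}$ over the faithfully flat extension $\grZ'$. Thus $G=H\sh$.

Fix a faithful representation $V$ of $H\rtimes\mu$. After adding its dual we have $H\subseteq\SL(V)$. The space $V$ is $M$-graded in such a way that $H(B')^\mu$ acts on $V\otimes B'$ by degree-preserving maps. The \emph{entries} of a point of $H$ will be its matrix entries in a homogeneous basis of $V$.

Let $\chi\in M$ have order $e$. Grade $k(u)=\bigoplus_{i=0}^{e-1}u^ik(u^e)$ by $\deg u=\chi$. A \emph{$\chi$-curve} is an element $c\in H(k(u))^\mu$ that is regular at $u=0$ and $u=\infty$. Its values $c(0)$ and $c(\infty)$ lie in $H^\mu(k)$. Let $R_\mu H$ be the subgroup generated by the elements $c(0)\inv c(\infty)$, for all $\chi$ and all $\chi$-curves $c$. It is normal in $H^\mu(k)$, and we define
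$$
\Lambda(H,\mu)\,=\,H^\mu(k)/R_\mu H.
$$
View $\chi$ as a character of $\mu$, and let $H_\chi$ be the identity component of $H^{\ker\chi}$. This group is reductive by \cite[A.8.12]{CGP}. Since $\ker\chi$ acts trivially on $k(u)$, a $\chi$-curve with $c(0)=1$ lies in $H_\chi$.

\begin{lemma}\label{lem:curves}
$R_\mu H\subseteq RG(\grZ)$.
\end{lemma}

\begin{proof}
The entries of a $\chi$-curve $c$ can be written $P_{ij}(u)/d(u^e)$, where $d$ is monic of some degree $m$, $d(0)\ne0$, and $\deg P_{ij}\le em$. Lift $\chi$ to $\gamma\in\Gamma$, substitute $u=t^\gamma X/(1-X)$, and multiply numerators and denominator by $(1-X)^{em}$. The new denominator lies in $\grZ[X]$. Its values at $0$ and $1$ are the units $d(0)$ and $t^{em\gamma}$. By \eqref{eq:points} we obtain an element of $G(\grZ\langle X\rangle)$ whose values at $0$ and $1$ are $c(0)$ and $c(\infty)$.
\end{proof}

Call $(H,\mu)$ \emph{anisotropic} if $H^\mu$ contains no nontrivial $k$-split torus. In general, let $S$ and $C$ be as in Th.~\ref{th:formula}. A cocharacter of $S$ with centralizer $C$ defines two opposite $\mu$-stable parabolic subgroups of $H$, with unipotent radicals $U_+$ and $U_-$. Let $\El(B)\subseteq G(B)$ be generated by $U_+\sh(B)$ and $U_-\sh(B)$. Also put
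$$
\Aone G(B)=\{g(1)\mid g\in G(B[X]),\ g(0)=1\}.
$$
As $\grZ$-schemes the $U_\pm\sh$ are vector bundles \cite[XXVI, 2.5]{SGA}. Hence $\El(B)\subseteq\Aone G(B)\subseteq RG(B)$.

Parts (b) and (c) of the next lemma are standard.

\begin{lemma}\label{lem:Levi}
\begin{enumerate}
\item[(a)] $(C/S,\mu)$ is anisotropic.
\item[(b)] $C\sh(B)/R\to(C/S)\sh(B)/R$ is bijective for $B=\grZ$ and for $B=K$.
\item[(c)] $G(K)=C\sh(K)\El(K)$, and $C\sh(K)/R\to G(K)/R$ is bijective.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The preimage in $C$ of a split torus of $(C/S)^\mu$ is a $\mu$-stable split torus $S_1$, and $\mu$ acts trivially on $S$ and on $S_1/S$. The action on $S_1$ factors through a finite group of automorphisms of its character lattice. These automorphisms are unipotent, hence trivial. So $S_1\subseteq H^\mu$, and $S_1=S$.

(b) The map $C\sh\to(C/S)\sh$ is a torsor under the split torus $S\sh=S_\grZ$. The rings $B$ and $B\langle X\rangle$ are factorial, so points with values in them lift. Moreover $S(B)=RS(B)$, because $1-X+Xb$ is a unit of $B\langle X\rangle$ for $b\in B^*$.

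(c) The equality is \cite[XXVI, 5.2]{SGA}, and it gives surjectivity. A point of $G(K\langle X\rangle)$ whose values at $0$ and $1$ lie in $C\sh$ factors through the open cell $U_-\sh\times C\sh\times U_+\sh$. Projecting it to $C\sh$ gives injectivity.
\end{proof}

\section{Specialization along monomial valuations}

\begin{lemma}\label{lem:bounded}
Let $F=\bigoplus_{\chi\in M}F_\chi$ be an $M$-graded field with $k\subseteq F_0$. Let $v$ be a real valuation of $F$, trivial on $k$, such that $v(\sum a_\chi)=\min v(a_\chi)$ for $a_\chi\in F_\chi$. Let $\OO$ be its valuation ring. Assume that the $M$-graded residue field $\ell$ is either $k$, or $k(u)$ with $u$ homogeneous and transcendental. If $(H,\mu)$ is anisotropic, then $H(F)^\mu\subseteq H(\OO)$.
\end{lemma}

\begin{proof}
Suppose $g\in H(F)^\mu$ is not in $H(\OO)$. Let $\mathcal L=V\otimes\OO$. For homogeneous $a\in F^*$, the image of $ag\mathcal L\cap\mathcal L$ in $V\otimes\ell$ is a graded subspace. These subspaces form a flag $\mathcal F$. Explicitly, choose an $\OO$-basis $(f_i)$ of $\mathcal L$ and $a_i\in F^*$ such that $(a_if_i)$ is a basis of $g\mathcal L$. Then the subspace attached to $a$ is spanned by the residues of those $f_i$ with $v(a)+v(a_i)\le0$. Every value of $v$ is attained by a homogeneous element. So $\mathcal F$ is unchanged if we allow all $a\in F^*$, and its formation commutes with extension of valued fields. The $v(a_i)$ have sum $0$ and are not all $0$. Hence $\mathcal F$ has a proper nonzero member.

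Extend $v$ to an algebraic closure $\overline F$, with valuation ring $\overline\OO$, and let $T$ be a maximal torus of $H_{\overline k}$. The Cartan decomposition \cite[7.3.4]{BT} gives $g=h_1zh_2$ with $h_1,h_2\in H(\overline\OO)$ and $z\in T(\overline F)$. Order the weights $\omega$ of $V$ by the real numbers $v(\omega(z))$. Only finitely many rational linear conditions are involved, so some cocharacter $\lambda$ of $T$ orders them in the same way. Over the residue field of $\overline\OO$, the flag $\mathcal F$ is then the translate by $\overline h_1$ of the weight flag of $\lambda$. The scheme-theoretic stabilizer in $H$ of a weight flag is the parabolic subgroup attached to the cocharacter or its inverse \cite[\S\,2.1]{CGP}. In particular, the $H$-orbit of this flag is closed in the flag variety of $V$.

If $\ell=k(u)$, replace each member $W$ of $\mathcal F$ by the reduction modulo $u$ of $W\cap(V\otimes k[u])$. The resulting flag is graded, and it lies in the same closed orbit. So in both cases we have a graded flag in $V$ which over $\overline k$ is the weight flag of a nontrivial cocharacter $\lambda'$ of $H$. Its stabilizer $P$ is a $\mu$-stable parabolic $k$-subgroup, possibly equal to $H$. Let $W$ be a proper nonzero member of the flag. Then $\det W$ is a $\mu$-invariant $k$-character of $P$. It is nontrivial on $\lambda'$, since $W$ carries the lowest weights of $\lambda'$ and the sum of all the weights is $0$.

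Next, $P$ has a $\mu$-stable Levi $k$-subgroup $L$. Indeed, the Levi subgroups form a torsor under the unipotent radical of $P$. That radical has a $\mu$-stable filtration whose quotients are vector groups with linear $\mu$-action \cite[XXVI, 1.9, 2.1]{SGA}. An affine-linear action of a diagonalizable group has a fixed $k$-point, so we find $L$ by descending through the filtration.

The character $\det W$ is nontrivial on the maximal central torus of $L$. The Galois group of $k$ and $\mu$ together act on the character lattice of this torus through a finite group, and they fix $\det W$. So they also fix a nonzero cocharacter. Its image is a nontrivial $k$-split torus in $H^\mu$, a contradiction.
\end{proof}

Fix an embedding $\Gamma\subseteq\R$. Let $v$ be the valuation of $K'$ with $v(\sum a_\gamma t^\gamma)=\min\{\gamma\mid a_\gamma\ne0\}$. Its residue field is $k$. If $(H,\mu)$ is anisotropic, Lemma~\ref{lem:bounded} gives a residue homomorphism
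$$
G(K)\to H^\mu(k),\qquad g\mapsto\overline g,
$$
which is the identity on $H^\mu(k)$.

\begin{lemma}\label{lem:spec}
If $(H,\mu)$ is anisotropic, the residue homomorphism maps $RG(K)$ into $R_\mu H$.
\end{lemma}

\begin{proof}
Take $g\in G(K(X))=H(K'(X))^\mu$ regular at $X=0$ and $X=\infty$. We must show that $\overline{g(0)}\equiv\overline{g(\infty)}$ modulo $R_\mu H$.

For $r\in\R$, let $v_r$ be the monomial valuation of $K'(X)$ with $v_r(t^\gamma X^i)=\gamma+ir$. If $r\notin\Q\Gamma$, its residue field is $k$. Otherwise let $e>0$ be minimal with $er\in\Gamma$. Then the residue field is $k(u)$, where $u$ is the residue of the homogeneous element $y=t^{-er}X^e$. By Lemma~\ref{lem:bounded}, every entry $f$ of $g$ satisfies
\begin{equation}\label{eq:nonneg}
v_r(f)\ge0\qquad\text{for all } r\in\R.
\end{equation}
Let $g_r$ denote the residue of $g$ for $v_r$.

Write each nonzero entry as a quotient of elements of $\grZ'[X]$. Call $r$ \emph{critical} if two monomials of one of these numerators or denominators have the same $v_r$-value. There are finitely many critical numbers, all in $\Q\Gamma$, and they cut $\R$ into open intervals. On such an interval $I$, each numerator and denominator has a single monomial of least value, independent of $r\in I$. So each nonzero entry has a leading monomial $at^\gamma X^i$ on $I$. By \eqref{eq:nonneg}, and because $I$ is open, either $\gamma+ir>0$ throughout $I$ or $\gamma=i=0$. Hence, for $r\in I$, the residue $g_r$ is an element $h_I\in H^\mu(k)$ that does not depend on $r$.

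For $r\gg0$ the leading monomials come from the lowest powers of $X$, and for $r\ll0$ from the highest. So $h_I=\overline{g(0)}$ on the last interval and $h_I=\overline{g(\infty)}$ on the first.

Now let $r$ be critical, with the interval $I$ on its left and $J$ on its right. We claim that $g_r\in H(k(u))^\mu$ is regular at $0$ and $\infty$, with values $h_J$ and $h_I$ there. Let $f$ be an entry. If $v_r(f)>0$, the same holds near $r$, and the corresponding entries of $g_r$, $h_I$ and $h_J$ vanish. If $v_r(f)=0$, let $au^j$ be the first term of the expansion at $u=0$ of the residue of $f$. Among monomials of equal $v_r$-value, the one with the lowest power of $X$ has least value on $J$. So the leading monomial of $f$ on $J$ is $ay^j$. Since $y$ has positive value on $J$, \eqref{eq:nonneg} gives $j\ge0$. The entry of $h_J$ is $a$ if $j=0$, and is $0$ if $j>0$. This proves the claim at $u=0$. The argument at $\infty$ is symmetric.

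Thus $g_r$ is a $\chi$-curve, for $\chi=\deg u$, and $h_I\equiv h_J$ modulo $R_\mu H$. Passing through all the critical numbers proves the lemma.
\end{proof}

In the next lemma $w$ is an indeterminate of $M$-degree $0$, and the intersection is taken in $K'((w))$.

\begin{lemma}\label{lem:scale}
Let $0\ne f\in\grZ$, and let $a_1,\dots,a_m\in\grZ'[1/f]$ with $v(a_i)\ge0$. There is a homomorphism of $M$-graded $k$-algebras
$$
\rho\colon\grZ'[1/f]\ \longrightarrow\ K'(w)\cap\grZ'((w))
$$
such that:
\begin{enumerate}
\item[(a)] $\rho(\grZ')\subseteq\grZ'[w^{\pm1}]$;
\item[(b)] for every $a$, the function $\rho(a)$ is regular at $w=1$, with value $a$;
\item[(c)] each $\rho(a_i)$ lies in $\grZ'[[w]]$, and its constant term is the residue $\overline a_i\in k$.
\end{enumerate}
\end{lemma}

\begin{proof}
After replacing $f$ by a power, write $a_i=P_i/f$ with $P_i\in\grZ'$. Approximate the inclusion $\Gamma\subseteq\R$ by a homomorphism to $\Q$ and clear denominators. This gives a homomorphism $\nu\colon\Gamma\to\Z$ that is strictly increasing on the finite set of exponents occurring in $f$ and the $P_i$. Put $\rho(t^\gamma)=t^\gamma w^{\nu(\gamma)}$. The lowest coefficient of $\rho(f)$ is the monomial of $f$ of least value, which is a unit of $\grZ'$. So $\rho(f)$ is invertible in $\grZ'((w))$, and (a) and (b) are clear. No exponent of $P_i$ is less than $v(f)$, which gives (c).
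\end{proof}

By \eqref{eq:points}, $\rho$ induces homomorphisms from $Y\sh(\grZ[1/f])$ to $Y\sh(K(w))$ and to $Y\sh(\grZ((w)))$, functorially in the group $Y$ with $\mu$-action. We denote them by $\rho$ as well.

\section{Proof of the theorems}

\begin{proof}[Proof of Theorems~\ref{th:main} and \ref{th:formula}]
Suppose first that $(H,\mu)$ is anisotropic. By Lemma~\ref{lem:curves} there are homomorphisms
\begin{equation}\label{eq:three}
\Lambda(H,\mu)\ \longrightarrow\ G(\grZ)/R\ \longrightarrow\ G(K)/R.
\end{equation}
Their composite is injective by Lemma~\ref{lem:spec}. Given $g\in G(K)$, its entries have value $\ge0$ by Lemma~\ref{lem:bounded}, so we may apply Lemma~\ref{lem:scale} to them. Then $\rho(g)\in G(K(w))$ is regular at $0$ and $1$, with values $\overline g$ and $g$. So the composite is also surjective.

If $g\in G(\grZ)$, its entries are Laurent polynomials whose exponents are all $\ge0$. The same holds for the opposite embedding of $\Gamma$ in $\R$, so the entries lie in $k$. Thus $G(\grZ)=H^\mu(k)$, and both maps in \eqref{eq:three} are bijective.

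Now let $(H,\mu)$ be arbitrary. By Lemma~\ref{lem:Levi}(a), what we have proved applies to $C/S$. Parts (b) and (c) of that lemma then give Th.~\ref{th:formula}. They also show that the composite
$$
C\sh(\grZ)/R\ \longrightarrow\ G(\grZ)/R\ \longrightarrow\ G(K)/R
$$
is bijective. It remains to see that the first arrow is surjective. We prove the stronger statement
\begin{equation}\label{claim}
G(\grZ)\,=\,C\sh(\grZ)\cdot\Aone G(\grZ).
\end{equation}

Take $g\in G(\grZ)$. By Lemma~\ref{lem:Levi}(c), there is a nonzero $f\in\grZ$ such that $g=c\varepsilon$ with $c\in C\sh(\grZ[1/f])$ and $\varepsilon\in\El(\grZ[1/f])$. Let $c'$ be the image of $c$ in $(C/S)\sh$. By Lemma~\ref{lem:bounded}, its entries in a faithful representation of $(C/S)\rtimes\mu$ have value $\ge0$. Choose $\rho$ as in Lemma~\ref{lem:scale} for $f$ and these entries. Then $\rho(c')\in(C/S)\sh(\grZ[[w]])$.

Since $\Pic(\grZ[[w]])=\Pic(\grZ)=0$, the point $\rho(c')$ lifts to $C\sh(\grZ[[w]])$. The lift differs from $\rho(c)$ by an element of $S(\grZ((w)))$. As $\grZ$ is a domain, each unit of $\grZ((w))$ is a power of $w$ times a unit of $\grZ[[w]]$. Therefore
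$$
\rho(c)=c_1\,\lambda(w)\qquad\text{with } c_1\in C\sh(\grZ[[w]])\text{ and }\lambda\text{ a cocharacter of }S.
$$

Give $G(\grZ((w)))$ the $w$-adic topology. The kernel $G_1$ of $G(\grZ[[w]])\to G(\grZ)$ is an open subgroup. Because the $U_\pm\sh$ are vector bundles over $\grZ$, the group $\El(\grZ[w^{\pm1}])$ is dense in $\El(\grZ((w)))$, which contains $\rho(\varepsilon)$. So there is $\varepsilon_1\in\El(\grZ[w^{\pm1}])$ with $\lambda(w)\rho(\varepsilon)\varepsilon_1\inv\lambda(w)\inv\in G_1$. Put
$$
b\,=\,\rho(g)\,\varepsilon_1\inv\lambda(w)\inv\,=\,c_1\cdot\lambda(w)\rho(\varepsilon)\varepsilon_1\inv\lambda(w)\inv .
$$
The first expression shows that $b\in G(\grZ[w^{\pm1}])$, and the second that $b\in c_1G_1\subseteq G(\grZ[[w]])$. Hence $b\in G(\grZ[w])$ and $b(0)=c_1(0)\in C\sh(\grZ)$. Setting $w=1$ gives
\begin{equation}\label{eq:last}
g\,=\,b(0)\cdot\big(b(0)\inv b(1)\big)\cdot\varepsilon_1(1).
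\end{equation}
The last two factors lie in $\Aone G(\grZ)$. This proves \eqref{claim}. By the reduction made at the start of \S\,2, Th.~\ref{th:main} follows for every graded field.
\end{proof}

We now draw three consequences. For the first, let $\tau$ be a unitary involution on a graded or ungraded division algebra $D$. Recall that $\SK(D,\tau)=\Sigma'_\tau(D)/\Sigma_\tau(D)$, where $\Sigma'_\tau(D)$ consists of the units with $\tau$-fixed reduced norm and $\Sigma_\tau(D)$ is generated by the $\tau$-fixed units.

\begin{corollary}[\cite{WY}, \cite{HW}]\label{cor:SK}
Let $\grE$ be a graded division algebra of finite rank over its center, with torsion-free abelian grade group, and let $Q=q(\grE)$. Then $\SK(\grE)\cong\SK(Q)$. If $\tau$ is a unitary graded involution on $\grE$, then $\SK(\grE,\tau)\cong\SK(Q,\tau)$.
\end{corollary}

\begin{proof}
In the unitary case let $\grZ=Z(\grE)^\tau$. The algebra $\grE$ is Azumaya over $Z(\grE)$, which is quadratic \'etale over $\grZ$. So the units of $\grE$ with $\tau$-fixed reduced norm form a reductive $\grZ$-group $G$. It is graded: give the coordinate dual to a homogeneous basis vector $e_i$ the degree $-\deg e_i$. We have $G(\grZ)=\Sigma'_\tau(\grE)$ and $G(q(\grZ))=\Sigma'_\tau(Q)$, and it is known that $RG(q(\grZ))=\Sigma_\tau(Q)$; see \cite{CM}. Moreover,
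$$
\Sigma_\tau(\grE)\,\subseteq\,RG(\grZ)\,\subseteq\,\grE^*\cap\Sigma_\tau(Q)\,=\,\Sigma_\tau(\grE).
$$
For the first inclusion, join a symmetric unit $s$ to $1$ by $1-X+Xs$. For the equality, order the grade group and take lowest homogeneous components, as in \cite[\S\,4]{WY}; this is a retraction $Q^*\to\grE^*$ commuting with $\tau$. Now apply Th.~\ref{th:main}.

In the nonunitary case take $G=\SL_1(\grE)$ over $Z(\grE)$. Then $RG(Z(Q))=[Q^*,Q^*]$ by Voskresenski\u\i's theorem (see \cite{G3}). The same argument applies, with the commutators $[1-X+Xa,\,b]$ as curves.
\end{proof}

We use below the theorem that $RG(K)=G(K)^+$ for a simply connected, absolutely almost simple, isotropic group over a field $K$ \cite[Th.~7.2]{G3}.

\begin{corollary}\label{cor:iso}
Let $G$ be a graded reductive group over $\grZ=k[t_1^{\pm1},\dots,t_n^{\pm1}]$, with $k$ any field and $n\ge1$. Suppose $G_K$ is simply connected, absolutely almost simple and isotropic. Then
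$$
G(\grZ)/\Aone G(\grZ)\,\cong\,G(K)/G(K)^+.
$$
If the $K$-rank is at least $2$, then $\Aone G(\grZ)=\El(\grZ)$.
\end{corollary}

\begin{proof}
The group $(C/S)\sh(K)$ is bounded, so $S_K$ is a maximal split torus of $G_K$. Hence $\El(K)=G(K)^+=RG(K)$, and surjectivity follows from Th.~\ref{th:main}. If $g\in G(\grZ)\cap\El(K)$, we may take $c=c_1=1$ in the proof above, and \eqref{eq:last} gives $g\in\Aone G(\grZ)$. In rank at least $2$ we have $G(\grZ[X])=G(\grZ)\El(\grZ[X])$ by \cite{S2}, since $\grZ$ is a regular domain containing a field. This gives the last assertion.
\end{proof}

\begin{corollary}\label{cor:closed}
In the setting of Th.~\ref{th:formula}, suppose $k$ is algebraically closed. Then $G(K)/R$ is finite. If $H^\mu$ is finite, then
$$
G(K)/R\ \cong\ H^\mu(k)\,\big/\,\big\langle (H_\chi)^\mu(k)\mid\chi\in M\big\rangle .
$$
\end{corollary}

\begin{proof}
The identity component of $H^\mu$ is reductive, so $(H,\mu)$ is anisotropic exactly when $H^\mu$ is finite. By Th.~\ref{th:formula} it suffices to treat this case and to identify the denominator with $R_\mu H$. The denominator contains $R_\mu H$, because a $\chi$-curve starting at $1$ lies in $H_\chi$.

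Conversely, $\mu$ acts on $H_\chi$ through a quotient with cyclic character group. This action defines a graded reductive group over $k[t^{\pm1}]$. The field $k(t)$ has dimension $\le1$, so every reductive $k(t)$-group is quasi-split by Steinberg's theorem. Its group of $R$-classes is therefore that of a torus. By \cite{CTS} this is the $H^1$ of another torus, which vanishes over $k(t)$. Now Th.~\ref{th:formula} gives $(H_\chi)^\mu(k)\subseteq R_\mu H$.
\end{proof}

\section{Examples}

In the first three examples $\operatorname{char}k\ne2$. We take $\Gamma_\grZ=\Z^n$ and $\Gamma=(\frac12\Z)^n$, so that $M=\mathbb F_2^n$, $\mu=\{\pm1\}^n$ and $K=k(t_1,\dots,t_n)$. For $a\in M$ write $t_a=\prod_{a_i=1}t_i$.

\begin{example}\label{ex:spin}
Let $k$ be algebraically closed, let $\Omega\subseteq M$ have at least three elements, and let $\varphi=\langle t_a\mid a\in\Omega\rangle$, a quadratic form over $K$. Let $\mathcal C$ be the binary code consisting of the subsets $I\subseteq\Omega$ with $|I|$ even and $\sum_{a\in I}a=0$. Then
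$$
\Spin(\varphi)(K)/R\ \cong\ \mathcal C\,\big/\,\langle I\in\mathcal C\mid |I|=4\rangle .
$$
Indeed, $\Spin(\varphi)$ is the generic fiber of $H\sh$, where $H$ is the spin group of a space with orthonormal basis $(e_a)_{a\in\Omega}$ and $\deg e_a=a$. A $\mu$-fixed element of $H$ acts diagonally on this space. So $H^\mu(k)=\{\pm e_I\mid I\in\mathcal C\}$, where $e_I=\prod_{a\in I}e_a$. For $\chi\neq0$, the group $H_\chi$ is the torus generated by the groups $\Spin_2$ of the pairs $\{a,a+\chi\}\subseteq\Omega$. If there are such pairs, its fixed points are the $\pm e_I$ with $I$ a union of an even number of them. Every word of weight $4$ is a union of two such pairs for some $\chi$. So the formula follows from Cor.~\ref{cor:closed}. For instance, the extended Golay code gives a form of dimension $24$ with $\Spin(\varphi)(K)/R\cong(\Z/2\Z)^{12}$.
\end{example}

\begin{example}\label{ex:E8a}
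Let $k$ be algebraically closed and let $H$ be simple of type $E_8$, with maximal torus $T$. Let $\theta\in H(k)$ be a Chevalley involution, so that $\theta$ acts on $T$ by inversion. Let
$$
\mu\,=\,T[2]\times\langle\theta\rangle\,\cong\,\{\pm1\}^9
$$
act by conjugation. (This subgroup was used in \cite{CS} to bound essential dimension.) We claim that $G=H\sh$ satisfies $G(K)/R\cong\Z/2\Z$, where $K=k(t_1,\dots,t_9)$.

Nonzero vectors in twice the root lattice have squared length at least $8$. So every root is nontrivial on $T[2]$, and two roots agree on $T[2]$ only if they are equal or opposite. It follows that the centralizer of $T[2]$ has identity component $T$. Its image in the Weyl group sends each root $\alpha$ to $\pm\alpha$, hence is $\{\pm1\}$. So this centralizer is $T\langle\theta\rangle$, and $H^\mu=\mu$.

The $\mu$-eigenspaces of $\Lie H$ are $\Lie T$, for the character $\chi_0$ with kernel $T[2]$, and the $240$ lines spanned by the vectors $e_\alpha\pm\theta e_\alpha$. These lines belong to distinct characters. We have $H_{\chi_0}=T$, so $(H_{\chi_0})^\mu=T[2]$. For any other $\chi$, the Lie algebra of $H_\chi$ is zero or is one of the $240$ lines. In the second case it lies in the Lie algebra of the $\mu$-stable subgroup $J_\alpha\cong\SL_2$ attached to a root $\alpha$. The $\ker\chi$-fixed subgroup of $J_\alpha$ is smooth with the same Lie algebra, so $H_\chi\subseteq J_\alpha$. Now $J_\alpha$ centralizes a $7$-dimensional subtorus of $T$, so it does not meet $T\theta$. Hence $(H_\chi)^\mu\subseteq T[2]$. Cor.~\ref{cor:closed} gives $G(K)/R\cong\mu/T[2]$. This proves Th.~\ref{th:E8}(a).
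\end{example}

\begin{example}\label{ex:E8b}
Let $L=k(\sqrt{d_1},\sqrt{d_2},\sqrt{d_3})$ have degree $8$ over $k$, and take $n=3$. For $0\ne a\in M$ put $d_a=\prod_{a_i=1}d_i$, and let $N_a=\langle1,-d_a\rangle$ be the norm form of $L_a=k(\sqrt{d_a})$. Set
$$
\NN=\textstyle\bigcap_{a\ne0}N_a(L_a^*),\qquad \NN_0=k^{*2}N_{L/k}(L^*),\qquad \varphi=\mathop{\perp}_{a\ne0}\,t_aN_a .
$$
We construct a group $G_8$ over $K=k(t_1,t_2,t_3)$, with Tits index $E_{8,1}^{91}$, such that
\begin{equation}\label{eq:KT}
G_8(K)/G_8(K)^+\ \cong\ \PSO(\varphi)(K)/R\ \cong\ \NN/\NN_0 .
\end{equation}
The group $\NN/\NN_0$ comes from \cite{STW}. The idea of using it to detect $R$-classes of projective similitudes is due to Gille \cite{G1}, who treated forms of dimension $8$.

We begin with the second isomorphism. Let $H=\PSO(\perp_{a\ne0}N_a)$, with $\mu$ acting on the summand $L_a$ through the character $a$. The generic fiber of $H\sh$ is $\PSO(\varphi)$. A similitude that represents a point of $H^\mu$ permutes the summands by a translation of $M$ preserving $M\setminus\{0\}$. So it preserves each $L_a$. Hence the identity component of $H^\mu$ is isogenous to the anisotropic torus $\prod\SO(N_a)$, and $(H,\mu)$ is anisotropic. Taking multipliers gives a surjection
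$$
m\colon H^\mu(k)\to\NN/k^{*2}.
$$
By Th.~\ref{th:formula} we must show that $R_\mu H=m\inv(\NN_0/k^{*2})$.

By \eqref{eq:three}, $R_\mu H$ consists of the points of $H^\mu(k)$ that are $R$-trivial over $K$. The elements of $\ker m$ come from the rational group $\SO(\varphi)$, so they are $R$-trivial. For $y\in L^*$, multiplication by $N_{L/L_a}(y)$ on each $L_a$ is a proper similitude with multiplier $N_{L/k}(y)$. It comes from the rational torus $R_{L/k}\Gm$, so it too is $R$-trivial. This proves one inclusion.

For the other, let $c$ be a $\chi$-curve with $c(0)=1$. It lies in the connected group $H_\chi$, so it preserves each eigenspace of $\ker\chi$. If $\chi=0$, put $s=u$. Then $c$ is represented by a similitude over $k(s)$ that preserves each of the blocks $N_a$. If $\chi\ne0$, put $s=u^2$ and choose $\sigma\in\mu(k)$ with $\chi(\sigma)=-1$. Then $c(-u)=\sigma c(u)\sigma\inv$. So $c$ is rational for the $k(s)$-structure spanned by the $L_a$ with $a(\sigma)=1$ and the $uL_a$ with $a(\sigma)=-1$. By Hilbert's Theorem~90 it is represented by a similitude over $k(s)$ that preserves each of the four blocks
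$$
sN_\chi\qquad\text{and}\qquad N_a\perp sN_{a+\chi}\quad(a\ne0,\ a(\sigma)=1).
$$

In either case, write the multiplier as $bs^j\prod p^{n_p}$, with $b\in k^*$ and $p\ne s$ monic irreducible. Modulo squares, $m(c(0))$ and $m(c(\infty))$ are its leading coefficients at $s=0$ and $s=\infty$. Their ratio is $\prod p(0)^{n_p}$. So it suffices to show that $p(0)\in\NN_0$ when $n_p$ is odd. Let $\kappa=k(\xi)$, where $p(\xi)=0$; then $p(0)=N_{\kappa/k}(-\xi)$. Each block has a multiplier of odd order at $p$. Taking second residues shows that each block becomes hyperbolic over $\kappa$.

If $\chi=0$, this says that $L$ embeds in $\kappa$, so $p(0)\in\NN_0$. If $\chi\ne0$, it says that $L_\chi$ embeds in $\kappa$ and that $\langle1,\xi\rangle\otimes N_a$ is hyperbolic for the three indices $a$ above. Take two of them, $a$ and $a'$. Then $-\xi$ is a norm from both $\kappa\otimes L_a$ and $\kappa\otimes L_{a'}$. By the well-known lemma on biquadratic norms, $-\xi$ is a square times a norm from $\kappa\otimes L_a\otimes L_{a'}$. (If $y$ and $z$ in the two quadratic algebras have norm $-\xi$, then $y\pm z$ has norm $-\xi(\operatorname{tr}y\pm\operatorname{tr}z)^2$. If both traces vanish, the two algebras are isomorphic and the assertion is clear.) Since $\kappa\otimes L_a\otimes L_{a'}$ is an $L$-algebra, we again get $p(0)\in\NN_0$. This proves the second isomorphism in \eqref{eq:KT}.

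The form $\varphi$ has dimension $14$, and it is anisotropic by Lemma~\ref{lem:bounded}. Its Witt class is $\bigotimes_i\langle1,t_i\rangle-\bigotimes_i\langle1,d_it_i\rangle$, which lies in $I^3K$. So $\varphi$ comes from a class in $H^1(K,\Spin_{14})$. The split group of type $E_8$ has a Levi subgroup with derived group $\Spin_{14}$ and center $\Gm$. Twisting by our class gives a $K$-group $G_8$ of type $E_8$ containing a torus $\Gm$ whose centralizer, modulo $\Gm$, is $\PSO(\varphi)$. So $G_8$ has index $E_{8,1}^{91}$. The proof of Lemma~\ref{lem:Levi}(b),(c) gives $G_8(K)/R\cong\PSO(\varphi)(K)/R$. Since $RG_8(K)=G_8(K)^+$, this completes the proof of \eqref{eq:KT}.

Finally, take $k=\Q(x)$ and $(d_1,d_2,d_3)=(x,x+1,x+4)$, the extension studied in \cite{STW}. We include a proof that $-x\in\NN\setminus\NN_0$. We have $-x=0-d_1=1-d_2=4-d_3$. So the quaternion algebras $(-x,d_i)$ split, hence so do all the $(-x,d_a)$, and $-x\in\NN$.

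The field $L$ is the function field of the elliptic curve $\EE\colon Y^2=X(X+1)(X+4)$, with $x=X\circ[2]$. The Galois group of $L/k$ consists of the maps $P\mapsto\pm P+P_0$ with $P_0\in\EE[2]$. This curve has conductor $24$ and rank $0$. Its rational points are those of $\EE[2]$ and the four points with $X=\pm2$ (curve 24A1 in \cite{Cr}). The former are the points above $x=\infty$, and the latter are the points above $x=0$. Summation of geometric points gives a homomorphism
$$
\eta\colon\operatorname{Div}(\EE)\to\EE(\Q)/\EE[2]\cong\Z/2\Z,
$$
which kills principal divisors and is invariant under the Galois group of $L/k$.

We claim that $\eta$ kills every closed point whose residue degree over the $x$-line exceeds $1$. The geometric points of such a closed point are paired off by some element $P\mapsto\pm P+P_0$ of the Galois group. If the sign is $-$, their sum lies in $\EE[2]$. If the sign is $+$, their sum is congruent modulo $\EE[2]$ to the image of a rational point under the dual isogeny $\EE/\langle P_0\rangle\to\EE$. At such an image, if it is not in $\EE[2]$, the value of $X-X(P_0)$ is a square. But none of $X$, $X+1$, $X+4$ is a square when $X=\pm2$. This proves the claim.

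Suppose now that $-x\in k^{*2}N_{L/k}(z)$ for some $z\in L^*$. Over a closed point of the $x$-line where the residue degree is $1$, the multiplicities of $\operatorname{div}z$ have even sum, except over $0$ and $\infty$, where the sum is odd. Hence $\eta(\operatorname{div}z)\neq0$, which is absurd. So $\NN\ne\NN_0$, and \eqref{eq:KT} gives Th.~\ref{th:E8}(b). The last assertion of Th.~\ref{th:E8} follows because a stably rational group has a single $R$-class \cite{CTS}.
\end{example}

\begin{example}\label{ex:sharp}
Th.~\ref{th:main} fails for reductive $\grZ$-groups that are not graded, even for tori. Let $k=\mathbb F_{p^2}$ and $\grZ=k[t^{\pm1}]$. Let $B=\grZ[y]/(y^{p^2}-y-t-t\inv)$, with quotient field $L$. Then $B/\grZ$ is \'etale and Galois with group $\Pi\cong(\Z/p\Z)^2$, and $L/K$ is totally ramified at $0$ and $\infty$. Let $T$ be the norm one torus of $B/\grZ$. A unit of $B$ of norm $1$ has no zeros or poles, so it is a constant $c\in k$ with $c^{p^2}=1$. Thus $T(\grZ)=1$.

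On the other hand, $T(K)/R\cong\widehat H^{-1}(\Pi,L^*)$ by \cite[Prop.~15]{CTS}. Let $J_L$ be the id\`ele group. There is an exact sequence
$$
\widehat H^{-1}(\Pi,L^*)\to\widehat H^{-1}(\Pi,J_L)\to\widehat H^{-1}(\Pi,J_L/L^*).
$$
By class field theory the right term is $\widehat H^{-3}(\Pi,\Z)\cong\Z/p\Z$. The middle term is $(\Z/p\Z)^2$, with one summand from each ramified place. Hence $T(K)/R\ne1$.
\end{example}

\end{document}
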